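\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,url,hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\kr}{\mathfrak{r}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
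\numberwithin{equation}{section}

\title[Growth and blow-downs of translators]{Growth and blow-downs of Gauss curvature translators in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove for every $n\ge2$ that a translator in $\R^{n+1}$ for the flow by a power $\alpha<\frac1{n+2}$ of the Gauss curvature is a smooth entire graph whose growth rate depends only on $n$ and $\alpha$, and that its rescaled level sets converge to a single closed shrinker. This was known for $n=2$, and it is the first half of a conjecture of B.~Choi. The second half, a classification, is shown to hold when the shrinker is integrable, and to fail for infinitely many $\alpha$ in each dimension $n\ge3$. The growth estimate comes from a theorem on Monge--Amp\`ere equations with right-hand sides of polynomial growth.
\end{abstract}

\maketitle

\section{Introduction}

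Let $n\ge2$ and $\alpha>0$. Under the $\alpha$-Gauss curvature flow ($\alpha$-GCF), a complete convex hypersurface in $\R^{n+1}$ moves with velocity $-K^\alpha\nu$, where $K$ is its Gauss curvature and $\nu$ its outer unit normal. A hypersurface $\Sigma$ which moves rigidly with velocity $\mathbf e_{n+1}$ is called a translator, and it satisfies $K^\alpha=-\nu_{n+1}$. Leaving vertical cylinders aside, we write
\begin{equation}\label{eq-graph}
\Sigma=\p\{(x,x_{n+1})\in\Omega\times\R: x_{n+1}>u(x)\}
\end{equation}
with $u$ convex on an open convex set $\Omega\subset\R^n$. In the smooth case
\begin{equation}\label{eq-translator}
\det D^2u=(1+|Du|^2)^{\frac{n+2}2-\frac1{2\alpha}}.
\end{equation}
For $\alpha<\frac12$ we use throughout the exponents
\[
m=\frac1\alpha-2,\quad \beta=m-n,\quad \sigma=\frac m{m+n},\quad
p=\frac1\sigma=\frac{1+(n-2)\alpha}{1-2\alpha},\quad q=\frac1{1-\sigma}=2+\frac\beta n .
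\]

Below the affine-critical power $\frac1{n+2}$, that is, for $\beta>0$, translators are the expected models for singularities of closed solutions. B.~Choi, K.~Choi and S.~Kim \cite{CCK1} proved that for $n=2$ all weak translators in this range are smooth and grow like $|x|^p$. Our first result removes the restriction on the dimension.

\begin{theorem}[Growth rate]\label{thm-growth}
Let $n\ge2$ and $\alpha\in(0,\frac1{n+2})$. Every translator in the geometric Alexandrov sense\footnote{See Definition \ref{def-translator}.} is the graph of a smooth function $u:\R^n\to\R$ with $D^2u>0$, and
\[
C^{-1}\le\liminf_{|x|\to\infty}|x|^{-p}u(x)\le\limsup_{|x|\to\infty}|x|^{-p}u(x)\le C
\]
for a constant $C$ depending only on $n$ and $\alpha$.
\end{theorem}

The two-sided bound can be sharpened to an asymptotic formula. For a function $\phi$ on $\Sp$ put $\kr[\phi]=\nabla^2\phi+\phi\,\mathrm{Id}$. We call a smooth function $\phi_*>0$ with $\kr[\phi_*]>0$ a \emph{shrinker} if $\cM(\phi_*)=0$, where
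\[
\cM(\phi)=\det\kr[\phi]-(1-\sigma)(\sigma\phi)^{-m-1}.
\]
Up to a fixed dilation, these are the support functions of the closed shrinking solitons of the $\frac\alpha{1-\alpha}$-GCF in $\R^n$.

\begin{theorem}[Unique blow-down]\label{thm-blowdown}
In Theorem \ref{thm-growth}, the functions $\lambda^{-p}u(\lambda x)$ converge in $C^\infty_{loc}(\R^n\setminus\{0\})$, as $\lambda\to\infty$, to a $p$-homogeneous function $\bar u$. The support function $\phi_*$ of $\{\bar u\le1\}$ is a shrinker, and $u-\bar u=O(|x|^p(\log|x|)^{-\gamma})$ for some $\gamma>0$.
\end{theorem}

For each shrinker $\phi_*$, B.~Choi \cite{Ch} constructed a finite-dimensional family $\mathcal X(\phi_*)$ of translators asymptotic to it; see Theorem \ref{thm-choi}. He conjectured \cite[Conjecture 3.5]{Ch} that every translator is asymptotic to a shrinker, and that it belongs to the corresponding family. Theorem \ref{thm-blowdown} is the first assertion. The next theorem decides the second. We call $\phi_*$ \emph{integrable} if each element of $\ker\cM'(\phi_*)$ is the initial velocity of a $C^1$ curve of shrinkers starting at $\phi_*$. The round shrinker has trivial kernel, and so is integrable, unless $\alpha$ is one of the numbers
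\[
\alpha_k=\frac1{k^2+(n-2)(k-1)},\qquad k=2,3,\dots .
\]

\begin{theorem}[Classification]\label{thm-class}
Let $\alpha\in(0,\frac1{n+2})$, and let $u,\bar u,\phi_*$ be as in Theorem \ref{thm-blowdown}.
\begin{enumerate}[(a)]
\item The translator belongs to $\mathcal X(\phi_*)$ if and only if $u-\bar u=O(|x|^{p-\delta})$ for some $\delta>0$. This is always the case if $\phi_*$ is integrable.
\item If $n\ge3$ and $\alpha=\alpha_k$ with $k\ge4$ even, there is a translator with round blow-down such that
\[
u(x)=\bar u(x)+\big(Y(x/|x|)+o(1)\big)\frac{|x|^p}{\log|x|}\qquad\text{as }|x|\to\infty,
\]
where $Y\ne0$ is a spherical harmonic of degree $k$. It belongs to none of the families $\mathcal X(\phi_*)$.
\end{enumerate}
\end{theorem}

In particular, the logarithm in Theorem \ref{thm-blowdown} cannot be replaced by a power of $|x|$. Above the affine-critical power, the growth rate $|x|^p$ is exceptional.

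\begin{theorem}[Rigidity]\label{thm-rigid}
Let $\alpha\in(\frac1{n+2},\frac12)$. An entire translator with $\limsup_{|x|\to\infty}|x|^{-p}u(x)<\infty$ is a translate of the rotationally symmetric one.
\end{theorem}

Other translators exist for all such $\alpha$ by Jian--Wang \cite{JW}, and at $\alpha=\frac1{n+2}$ there are paraboloids of arbitrary eccentricity. So the range of $\alpha$ in Theorem \ref{thm-growth} is optimal.

\bigskip

As in \cite{CCK1}, we obtain the growth rate from the Legendre transform $v=u^*$, which solves
\begin{equation}\label{eq-dual}
\det D^2v=(1+|y|^2)^{\beta/2}.
\end{equation}
The next theorem extends \cite[Theorem 1.2]{CCK1} to all dimensions and to non-radial densities, and it needs no doubling assumption. Here $\beta>0$ is arbitrary and $q=2+\beta/n$.

\begin{theorem}\label{thm-MA}
Given $n\ge2$, $\beta>0$ and $\Lambda\ge1$, there is $\e>0$ with the following property. Let $g:\Sp\to[\Lambda^{-1},\Lambda]$ be continuous, let $f_0(y)=|y|^\beta g(y/|y|)$, and let $0\le f\in L^1_{loc}(\R^n)$ satisfy
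\[
\limsup_{|y|\to\infty}|f(y)/f_0(y)-1|\le\e .
\]
Let $v$ be an Alexandrov solution of $\det D^2v=f$ on an open convex set $\cO$, all of whose sub-level sets are compact subsets of $\cO$. Then $\cO=\R^n$, and
\[
C^{-1}\le\liminf_{|y|\to\infty}|y|^{-q}v(y)\le\limsup_{|y|\to\infty}|y|^{-q}v(y)\le C
\]
with $C$ depending only on $n,\beta,\Lambda$ and $g$.
\end{theorem}

\begin{remark}
The smallness of $\e$ is needed: the conclusion fails for some doubling densities comparable to $|y|^\beta$ at infinity. See Proposition \ref{prop-example}.
\end{remark}

\bigskip

The proof in \cite{CCK1} rests on the planar theory of Daskalopoulos--Savin \cite{DS}. We use instead an entropy of the level sets of $u$, which is non-increasing in the height when $f=f_0$. For $\beta>0$ the entropy is large exactly when the level sets are eccentric. In that case a Pohozaev identity forces it to decrease at a definite rate, which beats the error caused by $f-f_0$. The same entropy is the Lyapunov function in the proof of Theorem \ref{thm-blowdown}.

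Several ideas come from elsewhere. A monotonicity formula which detects homogeneous solutions was found by Collins--Tong \cite{CT} for optimal transport with homogeneous densities. Proposition \ref{prop-entropy} was prompted by it; our version is attached to level sets and involves no derivative of $f$. One of its two terms is the entropy integral of the Gauss curvature flow \cite{AGN}. A different level-set formula, for $\det D^2v=f(v)$, is due to Jin--Mooney--Sen--Tu--Xiong \cite{JMSTX}. The Pohozaev identity is of the type used by Chou--Wang \cite{CW}; see also \cite{AR} for affine variations of the entropy. The uniqueness of blow-downs follows the method of Simon \cite{Si}, and Theorem \ref{thm-class}(b) follows the scheme of Adams--Simon \cite{AS}; see also \cite{CCR}. The matching of Jacobi fields in Theorem \ref{thm-class}(a) is the strategy of \cite{CCK3}, and its use for asymptotically round translators with $\alpha>\frac1{n+2}$ was anticipated in \cite[Example 3.2]{Ch}.

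For $n=2$ and $\alpha<\frac14$, the uniqueness of blow-downs and the full classification were proved in \cite{CCK2,CCK3}. In all dimensions, Urbas \cite{Ur} described the translators for $\alpha>\frac12$. Jian--Wang \cite{JW} showed that translators are entire for $\alpha<\frac1{n+1}$ and gave polynomial bounds with unspecified exponents. We do not classify the shrinkers for $n\ge3$ or the slowly converging translators, and we do not determine the growth of the non-symmetric translators for $\alpha>\frac1{n+2}$.

\section{Preliminary}\label{sec-prelim}

In this section we pass from a weak translator to the dual equation, and we describe the large sections of the solutions in Theorem \ref{thm-MA}. Convex functions are extended to lower semicontinuous functions $\R^n\to\R\cup\{\infty\}$, and $\dom F=\{F<\infty\}$.

A convex function $v$ is an \emph{Alexandrov solution} of $\det D^2v=f$ on an open set $\cO$ if $|\p v(A)|=\int_Af$ for all Borel sets $A\subset\cO$. If $u=v^*$, then $\p v(A)$ and $(Du)^{-1}(A)$ agree up to a null set. So the equation says that $Du$ pushes Lebesgue measure forward to $f\,dy$ on $\cO$. We recall Alexandrov's estimate \cite{Fi}: if $T=\{v\le h\}$ is a compact subset of $\cO$, then
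\begin{equation}\label{eq-alex}
(h-v(y))^n\le C_n\dist(y,\p T)(\diam T)^{n-1}\int_Tf\qquad\text{for }y\in T.
\end{equation}

\begin{definition}[Translator \cite{Ur,CCK1}]\label{def-translator}
A hypersurface of the form \eqref{eq-graph} is a translator in the geometric Alexandrov sense if $\mathcal H^n(G(A))=\int_A(-\nu_{n+1})^{1/\alpha}d\mathcal H^n$ for all Borel sets $A\subset\Sigma$. Here $G(A)$ is the set of outer unit normals of supporting hyperplanes at points of $A$.
\end{definition}

\begin{lemma}\label{lem-tube}
Let $F$ be convex, with $F^*$ finite near $0$. If $\dom F$ is not open, then $F^*$ is finite and Lipschitz on a half-tube $B_r+[0,\infty)e$, for some $r>0$ and $e\in\Sp$.
\end{lemma}

\begin{proof}
Let $y_0\in\dom F$ be a boundary point of $\dom F$, with outer normal $e$. Then $H(x)=F^*(x)-x\cdot y_0$ satisfies $H\ge-F(y_0)$, and $H(x+se)\le H(x)$ for $s\ge0$. Hence the convex function $H$ is bounded on $B_{2r}+[0,\infty)e$ for small $r$, and Lipschitz on the thinner tube.
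\end{proof}

\begin{proposition}\label{prop-dual}
Let $\Sigma$ be a translator with $0\in\Omega$, and $v=u^*$. Then $\cO=\dom v$ is open, the sub-level sets of $v$ are compact, and $v$ is an Alexandrov solution of \eqref{eq-dual} on $\cO$.
\end{proposition}

\begin{proof}
We have $\nu_{n+1}=0$ almost everywhere on $\Sigma\cap(\p\Omega\times\R)$, and the equator of $\mathbb S^n$ is a null set. Parametrizing the lower hemisphere by $y\mapsto(y,-1)/\sqrt{1+|y|^2}$, we get from Definition \ref{def-translator} that
\begin{equation}\label{eq-weak}
\int_{\p u(A)}(1+|y|^2)^{-\frac{n+1}2}dy=\int_{A\cap\Omega}(1+|Du|^2)^{\frac12-\frac1{2\alpha}}dx
\end{equation}
for Borel sets $A\subset\R^n$. The left side is always finite, so $Du$ is not bounded on any half-tube. By Lemma \ref{lem-tube}, $\cO$ is open. Since $u$ is bounded near $0$, $v$ is coercive, and its sub-level sets are compact.

By \eqref{eq-weak}, $\p u$ maps null sets to null sets. As $\cO=\p u(\R^n)$, almost every point of $\cO$ is a value of $Du$. Now take $A=(Du)^{-1}(A')$ with $A'\subset\cO$ in \eqref{eq-weak}. It shows that $Du$ pushes $(1+|Du|^2)^{\frac12-\frac1{2\alpha}}dx$ forward to $(1+|y|^2)^{-\frac{n+1}2}dy$. Therefore it pushes $dx$ forward to $(1+|y|^2)^{\beta/2}dy$.
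\end{proof}

We use two theorems of Caffarelli \cite{Ca1,Ca2}; see also \cite{Fi}. First, suppose that $\det D^2v$ lies between two positive constants in an open convex set. If the contact set of $v$ with a supporting plane has more than one point, then it has no extreme point in that open set. Second, a strictly convex solution with smooth positive right-hand side is smooth, with interior estimates depending on its modulus of convexity.

\begin{lemma}\label{lem-smooth}
If $v$ is an entire Alexandrov solution of \eqref{eq-dual} with $v(y)/|y|\to\infty$, then $v$ and $u=v^*$ are smooth on $\R^n$ with positive Hessians, and $u$ solves \eqref{eq-translator}.
\end{lemma}

\begin{proof}
Contact sets of $v$ are compact, so they have extreme points and must be single points. Thus $v$ is smooth, and $Dv$ is a diffeomorphism of $\R^n$ with inverse $Du$.
\end{proof}

We now turn to the setting of Theorem \ref{thm-MA}, with $m=n+\beta$ and $\sigma=m/(m+n)$. We shall reduce it to the following one.
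\begin{enumerate}
\item[(H)] $g$ is $C^1$; $v(0)=0=\min v$; and $|f-f_0|\le\e f_0$ outside some ball $B_R$, with $\e\le\frac12$.
\end{enumerate}
Until the end of Section \ref{sec-growth}, the constants $c,C$ and those implicit in $\asymp$ are \emph{universal}: they depend only on $n,\beta,\Lambda$. How large a ``large'' height must be may depend on $f$ and $v$. We write $T_h=\{v\le h\}$, $d\mu=f\,dy$ and $d\mu_0=f_0\,dy$. The next lemma is Caffarelli's argument for doubling measures \cite{Ca3}.

\begin{lemma}\label{lem-sections}
Assume \textup{(H)}. For large $h$,
\begin{gather}
|T_h|\,\mu_0(T_h)\asymp h^n,\qquad \mu_0(T_h)\asymp|T_h|\max_{T_h}|y|^\beta,\label{eq-volume}\\
-T_h\subset CT_h,\qquad(1+c)T_h\subset T_{2h}.\label{eq-balance}
\end{gather}
Moreover $\cO=\R^n$, and $\dom v^*$ is open.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the John ellipsoid of $T=T_h$, and $\mathcal B'$ the concentric ellipsoid of half the size. Every affine function $\ell$ satisfies $\int_{\mathcal B'}|\ell|^\beta\ge c|T|\max_T|\ell|^\beta$, as one sees by compactness after mapping $\mathcal B$ to $B_1$. Taking $\ell=y\cdot e$, with $e$ pointing to the farthest point of $T$, gives
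\[
\mu_0(\mathcal B')\asymp\mu_0(T)\asymp|T|\max_T|y|^\beta .
\]
In affine coordinates with $\mathcal B=B_1$ we have $|Dv|\le2h$ on $\mathcal B'$. Let $d$ be the distance to $\p T$ in these coordinates. The gradient bound and \eqref{eq-alex} give
\begin{equation}\label{eq-two}
|T|\,\mu(\mathcal B')\le Ch^n,\qquad(h-v(y))^n\le C\,d(y)\,|T|\,\mu(T).
\end{equation}
Note that $|T|\le C+C\mu_0(T)$ and $\mu(T)\le2\mu_0(T)+\mu(B_R)$. So the second inequality at $y=0$ shows that $\mu_0(T_h)\to\infty$. The ball $B_R$ is therefore negligible for large $h$, and $\mu(\mathcal B')\asymp\mu(T)\asymp\mu_0(T)$. Now \eqref{eq-two} yields \eqref{eq-volume}, and also $d\ge c$ on $T_{h/2}$. The latter gives $T_{h/2}+c(T_h-T_h)\subset T_h$, which implies \eqref{eq-balance} because $0\in T_{h/2}$.

Iterating \eqref{eq-balance} shows $\cO=\R^n$. Since $\mu$ gives infinite mass to every half-tube, $Dv$ is not bounded on one. By Lemma \ref{lem-tube}, $\dom v^*$ is open.
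\end{proof}

\section{Entropy and growth rate}\label{sec-growth}

This section contains the proofs of Theorems \ref{thm-MA} and \ref{thm-growth}. We start with a monotonicity formula, which holds for every $m>0$.

Let $v:\R^n\to[0,\infty)$ be a coercive Alexandrov solution of $\det D^2v=f$ with $v(0)=0$, and suppose that $u=v^*$ has open domain. Then $u\ge0=u(0)$. For $l>0$ the set $U_l=\{u\le l\}$ is a convex body with $0$ in its interior, and $u=l$ on $\p U_l$. Let $S(l,\cdot)$ be its support function. For $\theta\in\Sp$ define
\[
\rho(l,\theta)=\sup\{r>0:r\,\p_r^+v(r\theta)-v(r\theta)\le l\},\qquad D_l=\{r\theta:0\le r\le\rho(l,\theta)\}.
\]
The function $r\p_r^+v-v$ is non-decreasing in $r$, and it equals $u(x)$ for some $x\in\p v(r\theta)$. Thus $\rho$ is finite, since $\p u(U_l)$ is bounded, and $D_l=\{y:Dv(y)\in U_l\}$ up to a null set. As $Du$ pushes $dx$ to $f\,dy$, and $Dv(Du(x))=x$ almost everywhere,
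\begin{equation}\label{eq-transport}
\int_{U_l}F(x,Du(x))\,dx=\int_{D_l}F(Dv(y),y)f(y)\,dy
\end{equation}
for locally bounded Borel functions $F$.

For $x\in U_l$ we have $r\,x\cdot\theta\le l+v(r\theta)$. At $r=\rho$ there is $x\in\p v(\rho\theta)$ with $u(x)=l$, and then equality holds. Hence
\begin{equation}\label{eq-support}
S(l,\theta)=\min_{r>0}\frac{l+v(r\theta)}r=\frac{l+v(\rho\theta)}\rho .
\end{equation}
In particular $S$ is concave in $l$, and $\p_lS=1/\rho$ wherever the derivative exists. We set
\[
\phi=l^{-\sigma}S,\qquad\zeta=\frac l{\rho S}=\frac l{l+v(\rho\theta)}\in(0,1],\qquad\text{so that}\qquad l\,\p_l\phi=(\zeta-\sigma)\phi .
\]

\begin{definition}[Entropy]
With $d\omega=g\,d\theta$ and $I(l)=\int_{U_l}(l-u)\,dx$, let
\[
E(l)=m\,l^{-1-n\sigma}I(l)+\frac1{m\sigma^{m+1}}\int_{\Sp}\phi^{-m}d\omega .
\]
\end{definition}

\begin{proposition}\label{prop-entropy}
Put $W(y)=m(l+v(y))+y\cdot Dv(y)$. The function $E$ is locally Lipschitz, and $lE'=-\cD+\cR$ almost everywhere, where
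\begin{align*}
\cD&=\int_{\Sp}\phi^{-m}(\zeta-\sigma)(\sigma^{-m-1}-\zeta^{-m-1})\,d\omega\ \ge0,\\
\cR&=l^{-n\sigma}\int_{D_l}\Big(m-\frac{\sigma W}l\Big)(f-f_0)\,dy .
\end{align*}
\end{proposition}

\begin{proof}
Integration by parts gives
\begin{equation}\label{eq-ibp}
\int_{U_l}(x\cdot e)(Du\cdot e)\,dx=I(l)\qquad\text{for every }e\in\Sp .
\end{equation}
At $y=Du(x)$ we have $W=m(l-u)+(m+1)\,x\cdot Du$. So \eqref{eq-transport} yields
\begin{equation}\label{eq-f}
\int_{D_l}f=|U_l|=I'(l),\qquad\int_{D_l}Wf=\kappa I(l),\qquad\kappa:=mn+m+n .
\end{equation}
Next we use polar coordinates. We have $\p_r(r^m(l+v))=r^{m-1}W$, $\rho=l^{1-\sigma}/(\zeta\phi)$ and $m(1-\sigma)=n\sigma$. Therefore
\begin{equation}\label{eq-f0}
\int_{D_l}f_0=\frac{l^{n\sigma}}m\int\phi^{-m}\zeta^{-m}d\omega,\qquad
\int_{D_l}Wf_0=l^{1+n\sigma}\cJ,\quad\cJ:=\int\phi^{-m}\zeta^{-m-1}d\omega .
\end{equation}
Since $m(1+n\sigma)=\sigma\kappa$, these identities give
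\[
l\frac d{dl}\big(m\,l^{-1-n\sigma}I\big)=l^{-n\sigma}\int_{D_l}\Big(m-\frac{\sigma W}l\Big)f\,dy
=\int\phi^{-m}\zeta^{-m-1}(\zeta-\sigma)\,d\omega+\cR .
\]
Applying $l\frac d{dl}$ to the second term of $E$ gives $-\sigma^{-m-1}\int\phi^{-m}(\zeta-\sigma)\,d\omega$. Adding the two proves the formula.
\end{proof}

For the rest of the section we assume (H). By Lemma \ref{lem-sections}, the preceding discussion applies. Let $\phi_-(l)$ and $\phi_+(l)$ be the minimum and maximum of $\phi(l,\cdot)$.

\begin{lemma}\label{lem-size}
For large $l$ we have $-U_l\subset CU_l$ and
\[
E\asymp l^{-n\sigma}\mu_0(T_l)\asymp\phi_-^{-\beta/2},\qquad c\le\phi_+\le CE\phi_-^{1-n},\qquad E\ge c .
\]
Moreover, $\cJ\le CE$ and $|\cR|\le C\e E+o(1)$ as $l\to\infty$.
\end{lemma}

\begin{proof}
Let $U_l^\circ=\{y:S(l,y)\le1\}$ be the polar body. By \eqref{eq-support}, $S(l,y)\le2l$ when $v(y)\le l$, and $S(l,y)>l$ when $v(y)>l$. That is,
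\begin{equation}\label{eq-polar}
lU_l^\circ\subset T_l\subset2lU_l^\circ .
\end{equation}
So $-U_l\subset CU_l$ by \eqref{eq-balance}, and then $|U_l||U_l^\circ|\asymp1$ by John's lemma. With \eqref{eq-volume} we get $|U_l|\asymp l^n/|T_l|\asymp\mu_0(T_l)$. By convexity $I\asymp l|U_l|$. Also
\[
\int\phi^{-m}d\omega=m\,l^{m\sigma}\mu_0(U_l^\circ)\asymp l^{-n\sigma}\mu_0(T_l).
\]
Thus $E\asymp l^{-n\sigma}\mu_0(T_l)\asymp|l^{-\sigma}U_l|$. By \eqref{eq-polar}, $\max_{T_l}|y|\asymp l^{1-\sigma}/\phi_-$. So \eqref{eq-volume} gives
\[
\mu_0(T_l)^2\asymp l^{n+\beta(1-\sigma)}\phi_-^{-\beta}=l^{2n\sigma}\phi_-^{-\beta},
\]
and $E\asymp\phi_-^{-\beta/2}$. Comparing the volume of $l^{-\sigma}U_l$ with its inner and outer radii, we find $c\phi_-^{n-1}\phi_+\le E\le C\phi_+^n$. In particular $\phi_-^n\le C\phi_-^{-\beta/2}$. Hence $\phi_-\le C$ and $E\ge c$, and the bounds on $\phi_+$ follow.

On $B_R$ we have $W=O(l)$, and outside $B_R$ we have $f_0\le2f$. So \eqref{eq-f} and \eqref{eq-f0} give $\cJ\le CE+o(1)\le CE$. Finally $W\ge ml$, whence $|\cR|\le2\e\cJ+o(1)$.
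\end{proof}

The following estimate is the key point: a large entropy is dissipated at a definite rate.

\begin{proposition}\label{prop-key}
There are universal constants $\e_1,c_1>0$, and $E_0$ depending also on $\|g\|_{C^1}$, such that if $\e\le\e_1$, $l$ is large and $E(l)\ge E_0$, then $\cD(l)\ge c_1E(l)$.
\end{proposition}

\begin{proof}
Let $x_*$ be a point of $U_l$ farthest from $0$. Put $e=x_*/|x_*|$, $h=(\sigma^{-1}-1)\,l=nl/m$, and
\[
Z(y)=y\cdot Dv(y)-n\,(y\cdot e)(Dv(y)\cdot e).
\]
We compare the integrals of $Zf_0$ over $D_l$ and over $T_h$.

For $y\in T_h$, \eqref{eq-balance} gives $c\,y\cdot Dv(y)\le v((1+c)y)\le2h$, so $u(Dv(y))\le Cl$. Hence $Dv\in U_{Cl}\subset CU_l$ almost everywhere on $D_l\cup T_h$. Since $-U_l\subset CU_l$, we have $|x_*||y\cdot e|\le CS(l,y)$. Consequently
\begin{equation}\label{eq-Z}
|Z(y)|\le CS(l,y)\qquad\text{a.e. on }D_l\cup T_h .
\end{equation}

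\emph{Step 1: the integral over $D_l$.} By \eqref{eq-transport} and \eqref{eq-ibp}, $\int_{D_l}Zf=0$. By \eqref{eq-Z}, $\int_{D_l}|Z|f_0\le C\int S\rho^{m+1}d\omega=Cl^{1+n\sigma}\cJ$. As $Z$ is bounded on $B_R$ independently of $l$,
\begin{equation}\label{eq-step1}
l^{-1-n\sigma}\Big|\int_{D_l}Zf_0\Big|\le C\e E+o(1).
\end{equation}

\emph{Step 2: the integral over $T_h$.} The field $y-n(y\cdot e)e$ is divergence free, and $y\cdot Df_0=\beta f_0$. So
\[
\int_{T_h}Zf_0=\int_{T_h}(h-v)\big(\beta f_0-n(y\cdot e)\,\p_ef_0\big)\,dy .
\]
The first term is at least $\frac12\beta h\,\mu_0(T_{h/2})\ge c\,l\mu_0(T_l)$. For the second, write $|Df_0|\le C_g|y|^{\beta-1}$ and use
\[
|y\cdot e||y|^{\beta-1}\le\eta|y|^\beta+\eta^{-\beta}|y\cdot e|^\beta\qquad(\eta>0).
\]
By \eqref{eq-polar}, $|y\cdot e|\le Cl^{1-\sigma}/\phi_+\le C(\phi_-/\phi_+)\max_{T_l}|y|$ on $T_l\supset T_h$. By Lemma \ref{lem-size}, $(\phi_-/\phi_+)^\beta\le CE^{-2}$. So, by \eqref{eq-volume}, the second term is bounded in absolute value by $CC_g(\eta+\eta^{-\beta}E^{-2})\,l\mu_0(T_l)$. Choosing $\eta$ small and then $E_0$ large, we obtain
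\begin{equation}\label{eq-step2}
l^{-1-n\sigma}\int_{T_h}Zf_0\ge cE .
\end{equation}

\emph{Step 3: the difference.} Let $\tilde\rho$ be the radial function of $T_h$, and $\tau=S\tilde\rho/l$. We claim that
\begin{equation}\label{eq-tau}
0\le\sigma^{-1}-\tau\le C|\zeta-\sigma| .
\end{equation}
Taking $r=\tilde\rho$ in \eqref{eq-support} gives $\tau\le\sigma^{-1}$. If $\zeta\ge\sigma$, then $v(\rho\theta)\le h$, so $\tilde\rho\ge\rho$ and $\tau\ge\zeta^{-1}$. If $\zeta<\sigma$, then $\tilde\rho\le\rho$. In this case the monotonicity of $v(r\theta)/r$ gives $(\sigma^{-1}-1)/\tau\le1-\zeta$, that is, $\sigma^{-1}-\tau\le\frac{\sigma-\zeta}{\sigma(1-\zeta)}$. This proves \eqref{eq-tau}.

For $\zeta\in(0,1]$ we have $|\zeta^{-m-1}-\sigma^{-m-1}|\asymp|\zeta-\sigma|\zeta^{-m-1}$. So \eqref{eq-Z}, \eqref{eq-tau} and the Cauchy--Schwarz inequality yield
\begin{align*}
l^{-1-n\sigma}\int_{D_l\triangle T_h}|Z|f_0&\le C\int\phi^{-m}|\zeta^{-m-1}-\tau^{m+1}|\,d\omega\\
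&\le C\int\phi^{-m}\zeta^{-m-1}|\zeta-\sigma|\,d\omega\le C(\cJ\cD)^{1/2}.
\end{align*}
Together with \eqref{eq-step1} and \eqref{eq-step2}, this gives $cE\le C\e E+o(1)+C(E\cD)^{1/2}$. Since $E\ge c$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-MA}]
Under (H), Propositions \ref{prop-entropy} and \ref{prop-key} and Lemma \ref{lem-size} give a universal $\e_0>0$ with the following property. If $\e\le\e_0$, then $lE'\le-\frac12c_1E$ at almost every large $l$ with $E(l)\ge E_0$. Hence
\[
E(l)\le\max\big\{E_0,\ (l'/l)^{c_1/2}E(l')\big\}\qquad\text{for all large }l'\le l .
\]
So $E(l)\le E_0$ for large $l$. By Lemma \ref{lem-size}, $\phi$ then lies between positive constants depending only on $n,\beta,\Lambda,E_0$. By \eqref{eq-polar}, $T_l$ lies between two balls centered at $0$ with radii comparable to $l^{1/q}$. This is the assertion.

In general, take $\e=\e_0/2$. Move a minimum point of $v$ to the origin and subtract $\min v$. As $g$ is continuous, this affects neither the hypothesis nor the conclusion. Replacing $g$ by a sufficiently close $C^1$ function with values in $[\Lambda^{-1},\Lambda]$, we arrive at (H) with the constant $\e_0$.
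\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-growth}]
We may assume $0\in\Omega$. By Proposition \ref{prop-dual}, Theorem \ref{thm-MA} applies to $v=u^*$ with $g=1$. So $v$ is entire and comparable to $|y|^q$ at infinity, with constants depending only on $n$ and $\alpha$. Lemma \ref{lem-smooth} gives the regularity of $u$. Its growth follows by Legendre duality, since $\frac1p+\frac1q=1$.
\end{proof}

\section{Uniqueness of blow-downs}\label{sec-blowdown}

From now on, constants may depend on the solution, and $\delta$ denotes small positive numbers. In this section $\alpha\in(0,\frac12)$, and $u$ is an entire translator comparable to $|x|^p$ at infinity. It is smooth by Lemma \ref{lem-smooth}. After a translation, $u(0)=0$ and $Du(0)=0$. We use the notation of Section \ref{sec-growth} with $g=1$, and regard $\phi$ and $E$ as functions of $t=\log l$.

\begin{lemma}\label{lem-compact}
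The family $u_\lambda(x)=\lambda^{-p}u(\lambda x)$, $\lambda\ge1$, is precompact in $C^\infty_{loc}(\R^n\setminus\{0\})$. On $[0,\infty)\times\Sp$ all derivatives of $\phi$ are bounded, and $\phi$, $\zeta$, $\kr[\phi]$ have positive lower bounds. With $\psi=\zeta\phi=\sigma\phi+\phi_t$,
\begin{equation}\label{eq-phi}
\det\kr[\phi]=\big((1-\sigma)\psi-\psi_t\big)\psi^{-m-2}\big(1+e^{-2(1-\sigma)t}\psi^2\big)^{\beta/2}.
\end{equation}
\end{lemma}

\begin{proof}
The function $v_\lambda(y)=\lambda^{-q}v(\lambda y)$ solves $\det D^2v_\lambda=(\lambda^{-2}+|y|^2)^{\beta/2}$. Any sequence $\lambda\to\infty$ has a subsequence along which $v_\lambda$ converges locally uniformly to some $v_\infty$. The limit is comparable to $|y|^q$ on $\R^n$, and $\det D^2v_\infty=|y|^\beta$ away from $0$. Its contact sets are compact. If one had more than one point, it would have an extreme point other than $0$, contrary to Caffarelli's first theorem. So $v_\infty$ is strictly convex. By his second theorem, the convergence is smooth away from $0$, and $D^2v_\infty>0$ there. Thus $Dv_\infty$ is a diffeomorphism of $\R^n\setminus\{0\}$, and the Legendre transforms $v_\lambda^*=u_{\lambda^{q-1}}$ also converge smoothly away from $0$.

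Now $S(l,\theta)=x\cdot\theta$, where $x$ is determined by $u(x)=l$ and $Du(x)/|Du(x)|=\theta$. Replacing $u$ by $u_\lambda$ shifts $\phi$ in $t$ by $p\log\lambda$. So the bounds follow from this compactness and the inverse function theorem.

In the coordinates $(l,\theta)$ we have $x=S\theta+\nabla S$ and $y=Du(x)=\theta/S_l$. Hence $dx=S_l\det\kr[S]\,dl\,d\theta$ and $dy=-S_{ll}S_l^{-n-1}dl\,d\theta$. The relation $dx=(1+|y|^2)^{\beta/2}dy$ becomes
\begin{equation}\label{eq-S}
\det\kr[S]=-S_{ll}S_l^{-m-2}(1+S_l^2)^{\beta/2},
\end{equation}
which is \eqref{eq-phi}.
\end{proof}

The operator $\cM$ is the $L^2$-gradient of
\[
\cF(\phi)=\frac1n\int_{\Sp}\phi\det\kr[\phi]\,d\theta+\frac{1-\sigma}{m\sigma^{m+1}}\int_{\Sp}\phi^{-m}d\theta,
\]
whose first term is the enclosed volume. Since $\cF$ involves second derivatives, we include the Lyapunov--Schmidt proof \cite{Si,AS} of the gradient inequality.

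\begin{lemma}\label{lem-LS}
Let $\phi_*$ be a shrinker. There is $\vartheta\in(1,2]$ such that
\[
|\cF(\phi)-\cF(\phi_*)|\le C\|\cM(\phi)\|_{C^{0,1/2}}^\vartheta
\]
for $\phi$ near $\phi_*$ in $C^{2,1/2}$. If $\phi_*$ is integrable, one can take $\vartheta=2$.
\end{lemma}

\begin{proof}
The operator $\cM'(\phi_*)$ is elliptic and symmetric. Let $\Pi$ be the $L^2$-projection onto its kernel. The analytic map $\phi\mapsto\cM(\phi)+\Pi(\phi-\phi_*)$ from $C^{2,1/2}$ to $C^{0,1/2}$ has an analytic local inverse $\Psi$. Let $F$ be the restriction of $\cF\circ\Psi$ to the kernel.

Given $\phi$, put $\xi=\Pi(\phi-\phi_*)$ and $s=\|\cM(\phi)\|_{C^{0,1/2}}$. Then $\phi=\Psi(\xi+\cM(\phi))$, so $\|\phi-\Psi(\xi)\|_{C^{2,1/2}}\le Cs$. Hence $\|\cM\|_{C^{0,1/2}}\le Cs$ on the segment from $\phi$ to $\Psi(\xi)$, and
\[
|\cF(\phi)-F(\xi)|\le Cs^2,\qquad|DF(\xi)|\le Cs .
\]
The finite-dimensional \L ojasiewicz inequality $|F(\xi)-F(0)|\le C|DF(\xi)|^\vartheta$ gives the first assertion.

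Shrinkers near $\phi_*$ project to critical points of $F$. So if $\phi_*$ is integrable, every direction is tangent to a curve of critical points through $0$. The lowest non-constant homogeneous term of $F$ would then have vanishing gradient. Thus $F$ is constant, and we can take $\vartheta=2$.
\end{proof}

\begin{proposition}\label{prop-converge}
There are a shrinker $\phi_*$ and $\gamma>0$ such that $\phi(t)-\phi_*=O(t^{-\gamma})$ in every $C^k(\Sp)$. If $\phi_*$ is integrable, then $\phi(t)-\phi_*=O(e^{-\gamma t})$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-compact}, $D_l\subset B_{Cl^{1-\sigma}}$ and $W\le Cl$ on $D_l$. For $|y|\ge1$ we have $|f-f_0|\le C|y|^{\beta-2}$. Therefore
\begin{equation}\label{eq-error}
l^{-n\sigma}\int_{D_l}(1+W/l)\,|f-f_0|\,dy\le Ce^{-\delta t}.
\end{equation}
We fix such a $\delta\le2(1-\sigma)$. As $\zeta-\sigma=\phi_t/\phi$, Proposition \ref{prop-entropy} gives $\frac{dE}{dt}\le-c\|\phi_t\|_{L^2}^2+Ce^{-\delta t}$. So $E\ge0$ has a limit $E_\infty$, and
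\begin{equation}\label{eq-B}
B(t):=\int_t^\infty\|\phi_s\|_{L^2}^2\,ds+e^{-\delta t}\le C(E(t)-E_\infty)+Ce^{-\delta t}.
\end{equation}
Let $b(t)^2=B(t-1)-B(t+1)$. Then $b(t)\to0$ and $e^{-\delta t}\le Cb(t)^2$.

Differentiating \eqref{eq-phi} in $t$, we see that $\phi_t$ solves a linear uniformly elliptic equation in $(t,\theta)$. The coefficients are bounded, and the right-hand side is $O(e^{-\delta t})$, in every $C^k$. By interior estimates and \eqref{eq-phi},
\begin{equation}\label{eq-M}
\|\cM(\phi(t))\|_{C^1}\le C\big(\|\phi_t(t)\|_{C^1}+\|\phi_{tt}(t)\|_{C^1}+e^{-\delta t}\big)\le Cb(t).
\end{equation}

Next we compare $E$ with $\cF$. By \eqref{eq-f}, \eqref{eq-f0} and \eqref{eq-error}, up to errors $O(e^{-\delta t})$,
\begin{align*}
E&=\int\phi^{-m}\Big(\frac m\kappa\zeta^{-m-1}+\frac{\sigma^{-m-1}}m\Big)d\theta,\\
\cF(\phi)&=\int\phi^{-m}\Big(\frac{\zeta^{-m}}m+\frac{(1-\sigma)\sigma^{-m-1}}m\Big)d\theta .
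\end{align*}
Put $\kappa'=(m+1)(m+n)/\kappa$. As functions of $\zeta$, the first bracket and $\kappa'$ times the second have the same value and derivative at $\zeta=\sigma$. Hence
\begin{equation}\label{eq-EF}
|E(t)-\kappa'\cF(\phi(t))|\le Cb(t)^2 .
\end{equation}

The set of limit points of $\phi(t)$ as $t\to\infty$ is compact in $C^{2,1/2}$. By \eqref{eq-M} and \eqref{eq-EF}, it consists of shrinkers on which $\kappa'\cF=E_\infty$. Cover it by finitely many neighborhoods from Lemma \ref{lem-LS}, and take the smallest of their exponents $\vartheta$. Then \eqref{eq-B}--\eqref{eq-EF} give
\[
B(t-1)\le B(t)+b(t)^2\le Cb(t)^\vartheta\qquad\text{for large }t .
\]
With $B_j=B(2j-1)$, this reads
\begin{equation}\label{eq-recursion}
b(2j)^2=B_j-B_{j+1}\ge cB_j^{2/\vartheta}.
\end{equation}
Consequently
\[
\int_{2j-1}^{2j+1}\|\phi_t\|_{L^2}\,dt\le\sqrt2\,b(2j)\le C(B_j-B_{j+1})B_j^{-1/\vartheta}\le C\int_{B_{j+1}}^{B_j}s^{-1/\vartheta}ds .
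\]
Summing over $j$, we see that $\phi(t)$ converges in $L^2$ to some $\phi_*$, and that $\|\phi(t)-\phi_*\|_{L^2}\le CB_j^{1-1/\vartheta}$ for $t\ge2j-1$. By \eqref{eq-recursion}, $B_j=O(j^{-\vartheta/(2-\vartheta)})$ if $\vartheta<2$, and $B_j$ decays exponentially if $\vartheta=2$. If $\phi_*$ is integrable, we repeat the argument with $\vartheta=2$. Interpolation gives the estimates in $C^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-blowdown}]
Let $\bar u$ be the $p$-homogeneous function for which $\{\bar u\le1\}$ has support function $\phi_*$. By Proposition \ref{prop-converge}, $U_l$ lies between the two sets $(1\pm C(\log l)^{-\gamma})\{\bar u\le l\}$. This is the stated estimate for $u-\bar u$. Smooth convergence follows from Lemma \ref{lem-compact}.
\end{proof}

\section{Classification and slow convergence}\label{sec-class}

In this section we prove Theorem \ref{thm-class}. We say that a translator converges to $\phi_*$ \emph{at a power rate} if $S=l^\sigma\phi_*+O(l^{\sigma-\delta})$, or equivalently $u-\bar u=O(|x|^{p-\delta})$, for some $\delta>0$. This property is invariant under translations.

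Drop the last factor in \eqref{eq-S} and linearize at $l^\sigma\phi_*$. In the variable $t=\log l$, the result is
\[
\cL w:=w_{tt}+\big(1+(n-2)\sigma\big)w_t+\sigma(1-\sigma)Lw=0,\qquad Lw:=\phi_*\operatorname{tr}\big(\kr[\phi_*]^{-1}\kr[w]\big).
\]
The operator $L$ is self-adjoint for the weight $\phi_*^{-1}\det\kr[\phi_*]$. By the Brunn--Minkowski inequality, its eigenvalues satisfy
\[
n-1=\lambda_0>0=\lambda_1=\dots=\lambda_n>\lambda_{n+1}\ge\cdots;
\]
see \cite[Section 2]{Ch}. Let $\varphi_j$ be the corresponding basis of eigenfunctions fixed there, with $\varphi_0$ a multiple of $\phi_*$. The \emph{Jacobi fields} $e^{\gamma t}\varphi_j$ solve $\cL w=0$ when
\[
\gamma^2+(1+(n-2)\sigma)\gamma+\sigma(1-\sigma)\lambda_j=0 .
\]
For $j=0$ the roots are $\gamma_0:=\sigma-1$ and $-(n-1)\sigma$; if they coincide, $te^{\gamma_0t}\varphi_0$ is also counted as a Jacobi field. For $j\ge1$ there is one root $\gamma_j\ge0$, and the other is less than $\sigma-1$. Moreover, $\gamma_j<\sigma$ exactly when $\lambda_j>-(m+1)$, and $\ker\cM'(\phi_*)=\ker(L+m+1)$. For the round shrinker, $L=\Delta+n-1$, with eigenvalues $-(k-1)(k+n-1)$, $k\ge0$.

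\begin{theorem}[B.~Choi {\cite[Theorem 3.1]{Ch}}]\label{thm-choi}
Let $\alpha<\frac1{n+2}$, let $\phi_*$ be a shrinker, and let $N$ be the number of $j\ge0$ with $\gamma_j<\sigma$. There is a translation-invariant family $\mathcal X(\phi_*)$ of smooth entire translators, indexed by $\mathbf a=(a_0,\dots,a_{N-1})\in\R^N$, whose support functions satisfy:
\begin{enumerate}[(i)]
\item $S_{\mathbf 0}=l^\sigma\phi_*+O(l^{\sigma-\delta})$ for some $\delta>0$;
\item if $a_0=\dots=a_j=0$, and $\mathbf a'$ is obtained from $\mathbf a$ by changing $a_j$ to $b$, then $S_{\mathbf a'}-S_{\mathbf a}=l^{\gamma_j}(b\varphi_j+o(1))$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem-difference}
Let $\alpha\in(0,\frac12)$, and let the translators $u_1,u_2$ converge to $\phi_*$ at a power rate. Then either $u_1-u_2$ is constant, or $S_1-S_2=l^\gamma(\varphi+o(1))$. Here $\gamma\in[0,\sigma)$, and $\varphi$ is a non-zero combination of the $\varphi_j$ with $\gamma_j=\gamma$.
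\end{lemma}

\begin{proof}
By Lemma \ref{lem-compact} and interpolation, $\phi_1$ and $\phi_2$ converge to $\phi_*$ exponentially in every $C^k$. Subtracting their equations \eqref{eq-phi}, we find that $w=S_1-S_2$ solves a linear equation whose coefficients differ from those of $\cL$ by $O(e^{-\delta t})$ in every $C^k$.

Suppose $w=O(e^{\gamma t})$; this holds for some $\gamma<\sigma$. By interior estimates, $\cL w=O(e^{(\gamma-\delta)t})$. Choose $\gamma'\in(\gamma-\delta,\gamma-\delta/2)$ which is not a root. Expand $w$ in the $\varphi_j$ and solve each ordinary differential equation by variation of constants. This shows that $w$ is a sum of Jacobi fields with exponents in $(\gamma',\gamma]$, plus a remainder $O(e^{\gamma't})$. If the sum vanishes, we repeat the step. Thus either $w=o(l^{\sigma-1})$, or $w$ has a non-zero Jacobi field as leading term, with exponent in $[\sigma-1,\sigma)$.

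If that exponent is non-negative, we are done. Otherwise the leading term is a function of $t$ times $\phi_*$, or $w=o(l^{\sigma-1})$. Since $\p_lS_2=l^{\sigma-1}(\sigma\phi_*+o(1))$, in both cases $w/\p_lS_2$ converges uniformly to some $c_\infty\in[-\infty,\infty]$.

For real $c>c_\infty$ we get $S_1(l,\cdot)<S_2(l+c,\cdot)$ for large $l$. That is, $u_2\le u_1+c$ near infinity. By \eqref{eq-translator}, $u_2-u_1$ solves a linear elliptic equation without zeroth order term, so $u_2\le u_1+c$ everywhere. Likewise $u_2\ge u_1+c$ for all real $c<c_\infty$. Hence $c_\infty$ is finite and $u_2-u_1\equiv c_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}(a)]
Every member of $\mathcal X(\phi_*)$ converges at a power rate: start from (i), and use (ii) to change the coordinates from last to first.

Conversely, let $u$ converge at a power rate, and start with $\mathbf a=\mathbf 0$. If $u-u_{\mathbf a}$ is not constant, Lemma \ref{lem-difference} gives
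\[
S-S_{\mathbf a}=l^\gamma\Big(\sum_{\gamma_j=\gamma}b_j\varphi_j+o(1)\Big).
\]
Change these coordinates $a_j$ from $0$ to $b_j$, in decreasing order of $j$. By (ii), the new parameter satisfies $S-S_{\mathbf a}=o(l^\gamma)$, and its coordinates with $\gamma_j<\gamma$ still vanish. So we can repeat the step with a smaller exponent. After finitely many steps $u-u_{\mathbf a}$ is constant, and $u\in\mathcal X(\phi_*)$ by translation invariance. The assertion on integrable shrinkers follows from Proposition \ref{prop-converge}.
\end{proof}

For part (b) we return to the dual equation. Its radial solution $v_0$, with $v_0(0)=0$, is given by
\begin{equation}\label{eq-bowl}
v_0'(r)^n=n\int_0^rs^{n-1}(1+s^2)^{\beta/2}ds .
\end{equation}
It is asymptotic to $\bar v=c_*|y|^q$, where $(c_*q)^n(q-1)=1$. We first construct the slowly converging solution near infinity. In what follows $t=\log|y|$, and
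\[
\|w\|_{j,s}=\sup_{t\ge T}t^s\|w\|_{C^{j,1/2}([t,t+1]\times\Sp)}.
\]

\begin{lemma}\label{lem-exterior}
Let $n\ge3$ and $\alpha=\alpha_k$ with $k\ge4$ even. There is a spherical harmonic $Y\ne0$ of degree $k$ with the following property. For every large $T$, equation \eqref{eq-dual} has a solution $\bar v\,(1+z)^q$ on $\{|y|\ge e^T\}$ with $\|z-Y/t\|_{2,3/2}\le C$, where $C$ is independent of $T$.
\end{lemma}

\begin{proof}
The equation reads $\cN(z)=\frac\beta2\log(1+e^{-2t})$, where
\[
\cN(z)=\log\det D^2\big(\bar v(1+z)^q\big)-\beta t .
\]
This is an analytic function of the $2$-jet of $z$. It commutes with rotations and with shifts in $t$, and $\cN(0)=0$. Its linearization at $0$ is
\[
\cP z=A_2z_{tt}+A_1z_t+(\Delta+\lambda)z,\qquad A_2=\tfrac1{q-1},\quad A_1=\tfrac{2q-1}{q-1}+n-1,
\]
where $\lambda=nq=k(k+n-2)$. For $z$ independent of $t$,
\[
\cN(z)=(m+1)\log(1+z)+\log\det\kr[1+z],
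\]
with quadratic part $Q(z)=-\frac{m+1}2z^2-\frac12|\kr[z]|^2$.

We work with functions invariant under $O(n-1)$. Among them, $\ker(\Delta+\lambda)$ is spanned by the zonal harmonic $Y$, which is a Gegenbauer polynomial of index $\frac{n-2}2>0$. As $k$ is even, Dougall's linearization formula \cite[Section 6.8]{AAR} shows that $Y$ occurs with non-zero coefficient in the expansion of $Y^2$. That is, $\int Y^3\ne0$. Integration by parts and Bochner's formula give
\[
\int Y|\nabla Y|^2=\frac\lambda2\int Y^3,\qquad\int Y|\nabla^2Y|^2=\frac\lambda2\Big(\frac\lambda2-n+2\Big)\int Y^3 .
\]
Since $|\kr[Y]|^2=|\nabla^2Y|^2+(n-1-2\lambda)Y^2$ and $m+1=\lambda-n+1$, we obtain
\[
\int YQ(Y)=-\frac{\lambda(\lambda-2n)}8\int Y^3\ne0 .
\]
Let $\Pi$ be the $L^2$-projection onto $Y$. We scale $Y$ so that $\Pi Q(Y)=A_1Y$.

We seek $z=(t^{-1}+\eta(t))Y+\xi$ with $\Pi\xi=0$, in the unit ball of the norm
\[
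\|\eta\|_{0,3/2}+\|\eta'\|_{1,5/2}+\|\xi\|_{2,7/4}.
\]
Put $H=\frac\beta2\log(1+e^{-2t})-(\cN(z)-\cP z)$. The equation is equivalent to
\begin{equation}\label{eq-system}
(A_2\p_t+A_1)(\p_t+2/t)\eta=G_1,\qquad\cP\xi=G_2,
\end{equation}
where $G_2=H-\Pi H$ and
\[
G_1Y=\Pi H+\big(A_1t^{-2}+2A_1t^{-1}\eta-2A_2t^{-3}+2A_2(\eta/t)'\big)Y .
\]
On the unit ball, Taylor's formula gives $\cN(z)-\cP z=(t^{-1}+\eta)^2Q(Y)+O(t^{-11/4})$ in the local H\"older norms. The remainder consists of cubic terms, and of quadratic terms containing $\xi$ or a derivative of $t^{-1}+\eta$. By the normalization of $Y$, the terms $A_1t^{-2}$ and $2A_1t^{-1}\eta$ cancel in $G_1$. So $G_1=O(t^{-11/4})$ and $G_2=O(t^{-2})$, that is,
\[
\|G_1\|_{0,5/2}+\|G_2\|_{0,7/4}\le CT^{-1/4}.
\]
The same expansion shows that $(\eta,\xi)\mapsto(G_1,G_2)$ has Lipschitz constant at most $CT^{-1/4}$ in these norms.

It remains to find right inverses for the two operators in \eqref{eq-system}, bounded independently of $T$. For the first, put
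\[
\chi(t)=A_2^{-1}\int_T^te^{-A_1(t-s)/A_2}G_1(s)\,ds,\qquad\eta(t)=t^{-2}\int_T^ts^2\chi(s)\,ds .
\]
If $G_1=O(t^{-5/2})$, then $\chi=O(t^{-5/2})$, $\eta=O(t^{-3/2})$ and $\eta',\eta''=O(t^{-5/2})$, with the corresponding H\"older bounds.

For the second, extend $G_2$ to $\R\times\Sp$ by reflection in $t=T$. On harmonics of degree $j\ne k$, the characteristic roots of $\cP$ stay uniformly away from the imaginary axis. Their Green's functions on $\R$ are therefore bounded by $Ce^{-c|t|}$, uniformly in $j$. Convolution gives a solution with $\|\xi(t)\|_{L^2}\le C(T+|t-T|)^{-7/4}\|G_2\|_{0,7/4}$. Schauder estimates then give $\|\xi\|_{2,7/4}\le C\|G_2\|_{0,7/4}$.

For large $T$, the contraction principle now solves \eqref{eq-system}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}(b)]
We extend the exterior solution by a barrier argument, in the spirit of \cite{CL}. Let $R=e^T$. Rescale $v_0$ and the solution of Lemma \ref{lem-exterior} by $w\mapsto R^{-q}w(R\,\cdot)$. Both then have Hessian determinant $f_R=(R^{-2}+|y|^2)^{\beta/2}$. Using a fixed cutoff, let $w$ equal the first on $B_2$ and the second outside $B_3$. As $T\to\infty$,
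\[
\sup_{|y|\ge1}|y|^{2-q}|D^2w-D^2\bar v|\to0,\qquad\sup_{B_3\setminus B_2}|\det D^2w-f_R|\to0,
\]
and $\det D^2w=f_R$ elsewhere. In particular, $w$ is smooth and convex for large $T$. Since $q>2$ and $n\ge3$,
\[
\operatorname{tr}\big((D^2\bar v)^{-1}D^2|y|^{-1}\big)=\frac1{c_*q}\Big(\frac2{q-1}-(n-1)\Big)|y|^{-q-1}<0 .
\]
So we can fix a small $\e>0$, and then a large $T$, such that $w\pm\e/|y|$ have positive Hessians on $\{|y|\ge1\}$ and
\begin{equation}\label{eq-barrier}
\det D^2(w+\e/|y|)<f_R<\det D^2(w-\e/|y|)\qquad\text{for }|y|\ge1 .
\end{equation}

Let $v_j$ be the smooth convex solution of $\det D^2v_j=f_R$ in $B_j$ with $v_j=w$ on $\p B_j$; it exists by \cite{CNS}. We claim that $|v_j-w|\le\e\min\{1,|y|^{-1}\}$. Suppose that $v_j-w-\e\min\{1,|y|^{-1}\}$ has a positive maximum. By the comparison principle in $B_1$, it is attained at a point with $1\le|y|<j$. At that point $v_j-w-\e/|y|$ has a local maximum, which contradicts \eqref{eq-barrier}. The lower bound is proved in the same way.

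Let $j\to\infty$ along a subsequence, and undo the scaling. We obtain an entire solution $v$ of \eqref{eq-dual} with
\[
e(y):=v(y)-\bar v(y)=\big(qc_*Y(y/|y|)+o(1)\big)\frac{|y|^q}{\log|y|}.
\]
By Lemma \ref{lem-smooth}, $u=v^*$ is an entire translator, and its blow-down is the radial function $\bar u=\bar v^*$. The definition of the Legendre transform gives
\[
-e(D\bar u(x))\le u(x)-\bar u(x)\le-e(Du(x)).
\]
By Theorem \ref{thm-blowdown}, $Du-D\bar u=o(|x|^{p-1})$. This yields the stated expansion, with a non-zero multiple of $Y$. The convergence is not at a power rate, so $u$ lies in none of the families.
\end{proof}

\section{Sharpness of the hypotheses}\label{sec-sharp}

\begin{proof}[Proof of Theorem \ref{thm-rigid}]
The hypothesis gives $v\ge c|y|^q-C$. For large $h$ we therefore have $T_h\subset B_{Ch^{1/q}}$ and $\int_{T_h}(1+|y|^2)^{\beta/2}\le Ch^{m/q}$. By Proposition \ref{prop-dual}, we may apply \eqref{eq-alex} at a minimum point $y_0$ of $v$. It gives
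\[
\dist(y_0,\p T_h)\ge ch^{n-(n-1+m)/q}=ch^{1/q}.
\]
So $v$ is entire and comparable to $|y|^q$ at infinity, and Section \ref{sec-blowdown} applies to $u$.

The limit $\phi_*$ is a closed shrinker in $\R^n$ for the power $\frac\alpha{1-\alpha}>\frac1{n+1}$. All such shrinkers are round, by \cite{An} for $n=2$ and by \cite{BCD} for $n\ge3$. Since $1<m+1<n+1$, the kernel of $L+m+1$ is trivial. The only $\gamma_j$ in $[0,\sigma)$ is $0$, and its eigenfunctions are the functions $a\cdot\theta$, $a\in\R^n$.

By Proposition \ref{prop-converge}, both $u$ and the radial translator $u_0=v_0^*$ from \eqref{eq-bowl} converge to $\phi_*$ at a power rate. By Lemma \ref{lem-difference}, $S-S_0=a\cdot\theta+o(1)$ for some $a\in\R^n$. Translating $u_0$ by $a$ makes this difference $o(1)$. The same lemma then shows that $u-u_0(\cdot-a)$ is constant.
\end{proof}

\begin{proposition}\label{prop-example}
For all $n\ge2$ and $\beta>0$ there is a coercive entire solution of $\det D^2v=f$ such that $f\,dy$ is doubling and $C^{-1}|y|^\beta\le f\le C|y|^\beta$ for $|y|\ge1$, but
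\[
\liminf_{|y|\to\infty}|y|^{-q}v(y)=0,\qquad\limsup_{|y|\to\infty}|y|^{-q}v(y)=\infty .
\]
\end{proposition}

\begin{proof}
Choose $a>1/q>b$ close to $1/q$ with $(2+\beta)a+2(n-1)b=n$, and put
\[
c_1=(2+\beta)a,\qquad c_2=2a+\beta(a-b),\qquad c_3=2b .
\]
As $q>2$, we may assume $c_1<1+\beta$ and $c_2,c_3<1$. Write $y=(y_1,y')$. Let $v(0)=0$, and for $y\ne0$ let $v(y)$ be the unique $l>0$ with
\[
G(y,l):=|y_1|^{2+\beta}l^{-c_1}+y_1^2\,l^{-c_2}+|y'|^2l^{-c_3}=1 .
\]
Then $v\asymp|y_1|^{1/a}+|y_1|^{2/c_2}+|y'|^{1/b}$, with $2<2/c_2<1/a<q<1/b$. This gives the two limits, and shows that $v$ is differentiable at $0$.

Each summand of $G$ has the form $F=|s|^jl^{-c}$ with $s\in\R$, $j\ge2$ and $0<c<j-1$. For such exponents, the Hessian of $F$ in the direction $(\dot s,\dot l)$ is comparable to $|s|^{j-2}l^{-c}\dot s^2+F\dot l^2/l^2$. So $G$ is jointly convex, and hence $v$ is convex.

Differentiate $G(y,v(y))=1$ twice in a direction $\xi$, and use $-lG_l\asymp1$. With $l=v(y)$ we get
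\[
v_{\xi\xi}/l\asymp\big(|y_1|^\beta l^{-c_1}+l^{-c_2}\big)\xi_1^2+l^{-c_3}|\xi'|^2+(v_\xi/l)^2 .
\]
The last term is dominated by the others, because $|v_\xi|/l\le C|G_\xi|$ and $F_s^2\le C|s|^{j-2}l^{-c}$ when $F\le1$. Since $c_1+(n-1)c_3=n$ and $c_1-c_2=\beta b$, we conclude that
\[
f=\det D^2v\asymp|y_1|^\beta+v^{\beta b}\asymp|y_1|^\beta+|y_1|^{\beta b/a}+|y_1|^{2\beta b/c_2}+|y'|^\beta .
\]
This is comparable to $|y|^\beta$ for $|y|\ge1$. It is also comparable to a sum of positive powers of the $|y_i|$. Each of these is doubling on ellipsoids, by the first step in the proof of Lemma \ref{lem-sections}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} D.~Adams and L.~Simon, Rates of asymptotic convergence near isolated singularities of geometric extrema, \emph{Indiana Univ. Math. J.} 37 (1988), 225--254.

\bibitem{An} B.~Andrews, Classification of limiting shapes for isotropic curve flows, \emph{J. Amer. Math. Soc.} 16 (2003), 443--459.

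\bibitem{AGN} B.~Andrews, P.~Guan and L.~Ni, Flow by powers of the Gauss curvature, \emph{Adv. Math.} 299 (2016), 174--201.

\bibitem{AR} B.~Andrews and D.~Rajpal, Affine boosted Gauss curvature flow, arXiv:2611.25390.

\bibitem{AAR} G.~E.~Andrews, R.~Askey and R.~Roy, \emph{Special Functions}, Cambridge University Press, 1999.

\bibitem{BCD} S.~Brendle, K.~Choi and P.~Daskalopoulos, Asymptotic behavior of flows by powers of the Gaussian curvature, \emph{Acta Math.} 219 (2017), 1--16.

\bibitem{Ca1} L.~Caffarelli, A localization property of viscosity solutions to the Monge--Amp\`ere equation and their strict convexity, \emph{Ann. of Math.} 131 (1990), 129--134.

\bibitem{Ca2} L.~Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation, \emph{Ann. of Math.} 131 (1990), 135--150.

\bibitem{Ca3} L.~Caffarelli, Some regularity properties of solutions of Monge Amp\`ere equation, \emph{Comm. Pure Appl. Math.} 44 (1991), 965--969.

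\bibitem{CL} L.~Caffarelli and Y.~Li, An extension to a theorem of J\"orgens, Calabi, and Pogorelov, \emph{Comm. Pure Appl. Math.} 56 (2003), 549--583.

\bibitem{CNS} L.~Caffarelli, L.~Nirenberg and J.~Spruck, The Dirichlet problem for nonlinear second-order elliptic equations I, \emph{Comm. Pure Appl. Math.} 37 (1984), 369--402.

\bibitem{CCR} A.~Carlotto, O.~Chodosh and Y.~Rubinstein, Slowly converging Yamabe flows, \emph{Geom. Topol.} 19 (2015), 1523--1568.

\bibitem{Ch} B.~Choi, On existence of hypersurfaces translating by powers of Gauss curvature, arXiv:2204.09002.

\bibitem{CCK1} B.~Choi, K.~Choi and S.~Kim, Monge--Amp\`ere equations with right-hand sides of polynomial growth, arXiv:2404.01040.

\bibitem{CCK2} B.~Choi, K.~Choi and S.~Kim, Continuous family of surfaces translating by powers of Gauss curvature, arXiv:2402.17075.

\bibitem{CCK3} B.~Choi, K.~Choi and S.~Kim, Translating surfaces under flows by sub-affine-critical powers of Gauss curvature, arXiv:2104.13186.

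\bibitem{CW} K.-S.~Chou and X.-J.~Wang, The $L_p$-Minkowski problem and the Minkowski problem in centroaffine geometry, \emph{Adv. Math.} 205 (2006), 33--83.

\bibitem{CT} T.~C.~Collins and F.~Tong, Boundary regularity of optimal transport maps on convex domains, arXiv:2507.05395.

\bibitem{DS} P.~Daskalopoulos and O.~Savin, On Monge--Amp\`ere equations with homogeneous right-hand sides, \emph{Comm. Pure Appl. Math.} 62 (2009), 639--676.

\bibitem{Fi} A.~Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.

\bibitem{JW} H.~Jian and X.-J.~Wang, Existence of entire solutions to the Monge--Amp\`ere equation, \emph{Amer. J. Math.} 136 (2014), 1093--1106.

\bibitem{JMSTX} T.~Jin, C.~Mooney, A.~Sen, X.~Tu and J.~Xiong, Monotonicity, regularity and classification for the Monge--Amp\`ere obstacle problem, arXiv:2611.29855.

\bibitem{Si} L.~Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983), 525--571.

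\bibitem{Ur} J.~Urbas, Complete noncompact self-similar solutions of Gauss curvature flows I. Positive powers, \emph{Math. Ann.} 311 (1998), 251--274.

\end{thebibliography}

\end{document}
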